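\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\R}{\mathrm{R}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\pr}{\mathrm{pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
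\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}

\begin{document}

\title{Lifting alterations to finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every proper variety over an algebraically closed field of characteristic $p$ has, for each $N$, a smooth projective alteration that lifts to an Artin local ring in which $p^N \neq 0$. Thus the problem of lifting varieties up to alteration, which van Dobben de Bruyn showed to be unsolvable in characteristic $0$, is solvable to every finite order. We also show that quotients of discrete valuation rings do not suffice for this, however ramified they are: there is a surface no smooth proper cover of which lifts to $V/\pi^n$ when $n > e(p+1)/(p-1)$, where $e$ is the ramification index of $V$.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

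Let $k$ be an algebraically closed field of characteristic $p > 0$, and let $X$ be a proper variety over $k$. How far towards characteristic $0$ can one deform a smooth proper variety that dominates $X$? Even if $X$ is smooth, it may not move at all. Serre found varieties that do not lift to characteristic $0$ \cite{Ser61}, and there are simple examples that lift to no ring in which $p \neq 0$ \cite{AZ17}. These examples are dominated by liftable varieties, and it was a well-known problem whether all varieties are. Van Dobben de Bruyn showed that they are not \cite[Theorem 1]{vDdB21}. His obstruction lives on the generic fibre of a lift, so it leaves open whether the failure can occur at a finite stage: is there an $X$ for which a fixed power of $p$, or even $p$ itself, kills the deformation rings of all smooth proper varieties dominating $X$? Our main theorem says that there is no such $X$.

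\begin{theorem}
\label{thm:main}
Let $X$ be a proper variety over $k$, and let $N \geq 1$. Then there is a separable alteration $Y \to X$, with $Y$ smooth and projective, such that $Y$ lifts to an Artin local ring $A$ with residue field $k$ in which $p^N \neq 0$.
\end{theorem}

Here a lift of $Y$ to $A$ is a flat $A$-scheme with special fibre $Y$. As far as we know, Theorem \ref{thm:main} is new already for surfaces and $N = 1$. The ring $A$ is an explicit complete intersection depending only on $k$ and $N$, but its embedding dimension is large. One might hope to use a quotient of a highly ramified discrete valuation ring instead. This is impossible in general:

\begin{theorem}
\label{thm:dvr}
There is a smooth projective surface $X$ over $\overline{\F}_p$ with the following property. Let $V$ be a discrete valuation ring of characteristic $0$ with residue field $k$, uniformiser $\pi$ and absolute ramification index $e$. Let $Y$ be a smooth proper variety over $k$ with a dominant rational map to $X_k$. If $Y$ lifts to $V/\pi^n$, then
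\[ n \leq \frac{p+1}{p-1} \cdot e. \]
\end{theorem}

For example, if $p \geq 5$, then no such $Y$ lifts to $V/p^2$ for any $V$. Theorem \ref{thm:dvr} strengthens the conclusion of \cite[Theorem 1]{vDdB21} (for a different surface) to a bound independent of $Y$ and $V$. The proof in \cite{vDdB21} ends by exhibiting a line bundle no power of which lifts, and this cannot happen over an Artin ring. The method of Deligne--Illusie \cite{DI87} does work at finite order, but it requires an unramified lift, and its conclusions fail for ramified ones \cite{Lan95}. We use prismatic cohomology \cite{BS22} instead.

\subsection*{Outline of the proofs}
Suppose that $Y$ lifts modulo $x^n$, and let $c \in H^2(\Theta_Y)$ be the obstruction to lifting it modulo $x^{n+1}$, where $\Theta$ denotes the tangent sheaf. We write $x^n = ab$ in a larger ring, and cancel $c$ against the bracket of two first order deformations of a cover, with parameters $a$ and $b$. The cover is a Godeaux--Serre approximation \cite{Ser58} to the classifying stack of an infinitesimal group scheme $G$ over $Y$. The first deformation lets $G$ move $Y$, through a map $\rho$ from $G$ to the tangent bundle. The second twists the classifying stack by a class $\gamma \in H^2(\mathrm{Lie}\, G)$. Their bracket is $\rho(\gamma)$. To arrange that $\rho(\gamma) = c$, the Lie algebra of $G$ needs a very negative summand, and yet $G$ has to lift. Such a group scheme is found among the models of $\mu_p^r$ over projective space. A suitable choice of rings allows this step to be iterated, which gives Theorem \ref{thm:main}.

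For Theorem \ref{thm:dvr}, we construct a surface $X$ whose cotangent bundle is a sum of two ample line bundles. A lift of $Y$ to $V/\pi^n$ determines a truncation of mod $p$ prismatic cohomology, which we regard as a thickening of $Y$ in characteristic $p$. Any map from this thickening to $X$ factors through Frobenius, at the cost of some precision. A Kodaira type vanishing theorem restores the lost precision. Hence the map $Y \to X$ is infinitely divisible by Frobenius, which is absurd.

\subsection*{Organisation of this paper}
We prove Theorem \ref{thm:main} in \S \ref{sec:main}. It is reduced to a statement about one obstruction class in \S \ref{subsec:reduce}, the group scheme is built in \S \ref{subsec:group}, and the obstruction is cancelled in \S \ref{subsec:cancel}. Theorem \ref{thm:dvr} is the subject of \S \ref{sec:dvr}, which is independent of \S \ref{sec:main}.

\section{The main theorem}
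\label{sec:main}

Throughout this section, $V = \W(k)[\pi]/(\pi^{4p} - p)$. By an {\em Artin ring} we mean an Artin local $V$-algebra with residue field $k$. For positive integers $n_1,\dots,n_m$, set
\[ A(n_1,\dots,n_m) = V[[x_1,\dots,x_m]]/(x_1 \cdots x_m - \pi,\ x_1^{n_1},\dots,x_m^{n_m}). \]
The ring $V[[x_1,\dots,x_m]]/(x_1 \cdots x_m - \pi)$ is regular local with regular parameters $x_1,\dots,x_m$. It follows that $A(n_1,\dots,n_m)$ is an Artinian complete intersection, and that
\begin{equation}
\label{eq:socle}
\pi^{n-1} = (x_1 \cdots x_m)^{n-1} \neq 0 \quad \text{in } A(n,\dots,n).
\end{equation}

\begin{definition}
Let $A$ be an Artin ring. A proper variety over $k$ satisfies Condition $\calL(A)$ if it has a separable alteration that is smooth, projective, and lifts to $A$.
\end{definition}

\subsection{Reduction to a single obstruction class}
\label{subsec:reduce}

All the geometry in Theorem \ref{thm:main} is contained in the next statement, which is proved in \S \ref{subsec:cancel}.

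\begin{proposition}
\label{prop:key}
Let $R$ be a noetherian local $V$-algebra, and let $x \in R$ be a nonzerodivisor such that $\pi \in xR$ and $R/x$ is an Artin ring. Fix $n \geq 1$. Let $A$ be an Artin ring over $R/x^{n+1}$ containing elements $a,b$ with
\[ ab = x^n \qquad \text{and} \qquad a^2 = b^2 = xa = xb = 0. \]
Then every smooth projective variety that lifts to $R/x^n$ satisfies $\calL(A)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:key}]
As $A(1) = k$, Condition $\calL(A(1))$ holds for $X$ by de Jong's theorem \cite[Theorem 4.1]{dJ96}. We claim that
\begin{equation}
\label{eq:step}
\calL(A(n,n_2,\dots,n_m)) \ \Longrightarrow\ \calL(A(n+1,n+1,n_2,\dots,n_m)).
\end{equation}
To see this, take
\[ R = V[[x_1,\dots,x_m]]/(x_1 \cdots x_m - \pi,\ x_2^{n_2},\dots,x_m^{n_m}) \qquad \text{and} \qquad x = x_1. \]
Then $x$ is a nonzerodivisor dividing $\pi$, and $R/x^n = A(n,n_2,\dots,n_m)$. Call the first two variables of $A = A(n+1,n+1,n_2,\dots,n_m)$ by the names $y$ and $z$. Sending $x$ to $yz$ makes $A$ an algebra over $R/x^{n+1}$, and the elements $a = y^n$ and $b = z^n$ satisfy the required relations. Thus \eqref{eq:step} follows from Proposition \ref{prop:key}.

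Applying \eqref{eq:step} once to each variable, we pass from $A(n,\dots,n)$ in $m$ variables to $A(n+1,\dots,n+1)$ in $2m$ variables. Hence, for every $n$, the variety $X$ satisfies $\calL(A(n,\dots,n))$ with $2^{n-1}$ variables. For $n = 4pN+1$, we have $p^N \neq 0$ in this ring by \eqref{eq:socle}.
\end{proof}

\subsection{A finite flat group scheme over projective space}
\label{subsec:group}

Fix integers $s \geq 2$ and $d \geq 0$, and write $\P = \P^s_V$ and $S = \Omega^2_{\P/V}$. The Koszul complex gives an exact sequence of vector bundles
\begin{equation}
\label{eq:koszul}
0 \to S \to \calO(-2)^{\oplus \binom{s+1}{2}} \to \calO(-1)^{\oplus (s+1)} \to \calO \to 0.
\end{equation}
Using the quadratic monomials to embed $\calO(-2)$ in a trivial bundle, we view $S$ as a subbundle of some $\calO^r$, defined over $\Z$. We identify a vector bundle with its total space.

We need a group scheme whose reduction modulo $\pi$ has the Frobenius kernel of $S$ as a direct factor. It is obtained from $\mu_p^r$ by N\'eron blowups, as in the classical constructions of models of $\mu_p$ and $\mu_{p^2}$ over a discrete valuation ring \cite{WW80,Tos10}; here the centre of the last blowup varies over $\P$.

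\begin{lemma}
\label{lem:group}
Let $A$ be an Artin ring. There exist a finite locally free group scheme $G$ over $\P_A$ whose fibres are infinitesimal of height one, a projective bundle $\overline{Z} \to \P_A$ with a $G$-action, and an open subscheme $Z \subset \overline{Z}$, satisfying the following:
\begin{enumerate}
\item The complement of $Z$ has codimension $d+1$ in each fibre of $\overline{Z} \to \P_A$, and $G$ acts freely on $Z$.
\item Modulo $\pi$, there is a homomorphism $\mathrm{pr}:G \to S$ to the additive group of $S$.
\item Let $b \in A$ satisfy $b^2 = \pi b = 0$. Then each local section $v$ of $\calO^r$ on $\P$ defines a $G$-equivariant automorphism $\tau(bv)$ of $Z$ over the corresponding open subset of $\P_A$. It is the identity on the special fibre, and it is additive in $v$.
\item If the section $v$ in (3) lies in $S$, then $\tau(bv)$ is the action of a section $g$ of $G$ with $\mathrm{pr}(g) = bv$.
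\end{enumerate}
\end{lemma}
\begin{proof}
Let $S' \subset \calO^r$ be the pullback of $S \subset \calO^r$ along the endomorphism of $\P$ that raises the coordinates to the $p$-th power. Consider the following lattices in $\calO^r[1/\pi]$:
\[ E = S + \pi\calO^r, \qquad E' = S' + \pi^p\calO^r, \qquad E^+ = \pi^{-1}S + \pi\calO^r. \]
Locally on $\P$, after permuting coordinates, $S$ and $S'$ are the graphs of matrices $M$ and $M'$, and the entries of $M'$ are congruent modulo $p$ to the $p$-th powers of those of $M$. The three lattices are then vector bundles with coordinates $(u,w)$, given by
\[ E = \{(u,Mu+\pi w)\}, \quad E' = \{(u,M'u+\pi^p w)\}, \quad E^+ = \{(\pi^{-1}u,\pi^{-1}Mu+\pi w)\}. \]

Set $\lambda = \pi^3$. Products and powers of vectors will be taken coordinatewise. Since $\lambda\calO^r \subset \pi E$ and $\lambda^p\calO^r \subset \pi E'$, the formulas $g+h+\lambda gh$ and $g+h+\lambda^p gh$ define commutative monoid schemes on $E$ and $E'$. They are additive groups modulo $\pi$, and they are group schemes over $A$. The polynomial
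\[ \psi(g) = \frac{(1+\lambda g)^p - 1}{\lambda^p} \]
intertwines the two laws. It has no constant term, and $\psi(g) \equiv g^p \bmod \pi^{p+1}$ because $p/\lambda^{p-1} = \pi^{p+3}$. As $p \equiv 0 \bmod \pi^{p+1}$, we get
\[ \psi(u,Mu+\pi w) \equiv (u^p,\ M'u^p + \pi^p w^p) \mod \pi^{p+1}. \]
Thus $\psi$ defines a homomorphism $E \to E'$ that reduces to $(u,w) \mapsto (u^p,w^p)$ modulo $\pi$. Over $A$, it is therefore finite and flat. We let $G$ be its kernel. Modulo $\pi$, the map $E \to \calO^r$ lands in $S$, which gives (2).

Let $E$ act linearly on $H = \calO \oplus \calO^r \oplus E^+$ by
\[ g \cdot (h_0,h_1,h_2) = (h_0,\ h_1 + h_0g + \lambda gh_1,\ h_2 + h_0g + \lambda gh_2). \]
This is an action, since it multiplies $h_0 + \lambda h_i$ by $1+\lambda g$. It preserves the lattice because $E \subset E^+$ and $\lambda gh_2 \in \pi^2\calO^r \subset \pi E^+$. Let $\overline{Z}$ be the bundle of lines in $H^{\oplus(d+1)}$ over $\P_A$, and let $Z$ be the locus where at least one of the $d+1$ coordinates $h_0$ is invertible. Modulo $\pi$, on the chart where one of them equals $1$, the group $G$ acts on the corresponding summand by translations through
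\[ E \to \calO^r \oplus E^+, \qquad (u,w) \mapsto \big((u,Mu),(0,w)\big). \]
This map is a closed immersion, so the action on $Z$ is free modulo $\pi$. By Nakayama's lemma applied to the stabiliser, it is free. This proves (1).

Finally, let $\tau(bv)$ act on each copy of $H$ by $(h_0,h_1,h_2) \mapsto (h_0,h_1+h_0bv,h_2)$. It commutes with $G$ as $\lambda b = 0$, so (3) holds. If $v$ lies in $S \subset E$, then $g = bv$ is a section of $E$, and $\psi(g) = 0$ as $b^2 = \pi b = 0$. Since $S \subset \pi E^+$, the section $g$ maps to zero in $E^+$ over $A$. Hence $g$ acts as $\tau(bv)$, which proves (4).
\end{proof}

\subsection{Cancelling the obstruction}
\label{subsec:cancel}

We use Teichm\"uller lifts in the following form. Let $(A,\mathfrak{m})$ be an Artin ring. In any $A$-algebra, a congruence $f \equiv f' \bmod \mathfrak{m}^j$ with $j \geq 1$ implies $f^p \equiv f'^p \bmod \mathfrak{m}^{j+1}$. Hence, if $q$ is a large power of $p$, then $f^q$ depends only on $f \bmod \mathfrak{m}$. So on any $A$-scheme, the $q$-th powers of functions, line bundles and sections on the special fibre have canonical multiplicative lifts.

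Our construction will first produce a lift of a non-proper variety. The next lemma lets us cut it down.

\begin{lemma}
\label{lem:cut}
Let $\calU$ be a flat scheme over an Artin ring $A$ whose special fibre $U$ is a dense open subset of a projective variety $\overline{U}$. Then there are an ample line bundle $L$ on $\overline{U}$ and a lift of $L|_U$ to $\calU$ with the following property: the sections of $L$ whose restrictions to $U$ lift to $\calU$ form a linear system that is basepoint free on $\overline{U}$ and embeds $U$.
\end{lemma}
\begin{proof}
Choose an ample globally generated line bundle on $\overline{U}$ with finitely many non-zero sections whose common zero set is $\overline{U} - U$. Passing to $q$-th powers, we get an ample line bundle $L_1$ with a lift to $\calU$, such that $L_1$ is generated by liftable sections, and $U = \bigcup_j \overline{U}_{h_j}$ for liftable sections $h_j$. Let $\tilde{h}_j$ lift $h_j$. The scheme $\calU_{\tilde{h}_j}$ is affine, since its special fibre is. So any function $f$ on $\overline{U}_{h_j}$ lifts to a function $\tilde{f}$ on it. For $m \gg 0$, the section $\tilde{h}_j^m\tilde{f}$ extends to $\calU$, and $h_j^mf$ extends to $\overline{U}$. These extensions agree on $U$, as $U$ is integral. Letting $f$ run through finite sets of generators of the $k$-algebras $\calO(\overline{U}_{h_j})$, we see that $L = L_1^m$ works for $m \gg 0$.
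\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $Y$ be a smooth projective variety of dimension $d$ with a lift $\calY$ to $R/x^n$. Write $\calY_1 = \calY \otimes R/x$, and let $\Theta$ be the tangent sheaf of $\calY_1$ over $R/x$. Choose an embedding $Y \subset \P^s_k$ with $s \geq 2$ and coordinates $X_0,\dots,X_s$. Let $G$ and $Z$ be as in Lemma \ref{lem:group}.

Lift the affine open subscheme $\{X_i \neq 0\}$ of $\calY$ to a smooth $R/x^{n+1}$-scheme $\calU_i$. For $i < j$, choose an isomorphism $\theta_{ij}$ from $\calU_j$ to $\calU_i$ over $\{X_iX_j \neq 0\}$ that is the identity modulo $x^n$. As $x^nR/x^{n+1}R \simeq R/x$, we can write
\begin{equation}
\label{eq:obstruction}
\theta_{ij}\theta_{jl}\theta_{il}^{-1} = \mathrm{id} + x^nc_{ijl} \qquad (i < j < l)
\end{equation}
for a \v{C}ech cocycle $c$ with values in $\Theta$. By changing the $\theta_{ij}$, we can change $c$ by any coboundary.

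\smallskip\noindent{\em Step 1: a map to $\P$.}
Let $q$ be a power of $p$, large enough that Teichm\"uller lifts exist over both $R/x^{n+1}$ and $A$, and that
\begin{equation}
\label{eq:serre}
H^2(Y,\Theta_Y(q)) = H^1(Y,\Theta_Y(2q)) = 0.
\end{equation}
The Teichm\"uller lifts of the functions $(X_j/X_i)^q$ define maps $\phi:\calU_i \to \P$. Being canonical, they commute with the $\theta_{ij}$. In particular, they glue to a map $\phi:\calY_1 \to \P$, and $\phi^*\calO(1)$ lifts $\calO_Y(q)$.

\smallskip\noindent{\em Step 2: expressing $c$ in terms of $S$.}
Let $\gamma \in H^2(\P,S)$ be the class of \eqref{eq:koszul}. Up to sign, the map $\rho \mapsto \rho(\phi^*\gamma)$ is the composite of the connecting maps
\[ \Hom(\phi^*S,\Theta) \to \Ext^1(\phi^*\Omega^1_{\P/V},\Theta) \to H^2(\calY_1,\Theta). \]
Their cokernels embed in sums of copies of $H^1(\calY_1,\Theta \otimes \phi^*\calO(2))$ and $H^2(\calY_1,\Theta \otimes \phi^*\calO(1))$ respectively. These groups vanish by \eqref{eq:serre} and d\'evissage. So there is a map $\rho:\phi^*S \to \Theta$ carrying $\phi^*\gamma$ to the class of $c$. Represent $\gamma$ by a cocycle $\gamma_{ijl}$ on the standard cover of $\P$. After adjusting the $\theta_{ij}$, we have the first of the equations
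\begin{equation}
\label{eq:cocycles}
c_{ijl} = \rho(\gamma_{ijl}), \qquad \gamma_{ijl} = v_{ij} + v_{jl} - v_{il}.
\end{equation}
The second holds for suitable sections $v_{ij}$ of $\calO^r$, because $H^2(\P,\calO^r) = 0$.

\smallskip\noindent{\em Step 3: the action of $G$.}
From now on, we base change the $\calU_i$ and $\theta_{ij}$ to $A$. Let $B$ be an $A$-algebra, let $y \in \calU_i(B)$, and let $g \in G(B)$ lie over $\phi(y)$. As $x$ divides $\pi$, the element $\rho(\pr(g))$ is defined as a $B/x$-valued tangent vector at $y$. Since $xa = a^2 = 0$, multiplying it by $a$ gives a derivation with values in the square-zero ideal $aB$. We may thus set
\[ g \cdot y = y + a\,\rho(\pr(g)). \]
We have $\phi(g \cdot y) = \phi(y)$, since the two points agree modulo the maximal ideal of $A$. As $\pr$ is a homomorphism and $a^2 = 0$, this defines an action of $G$ on $\calU_i$ over $\P_A$. The $\theta_{ij}$ are the identity modulo $x$, and $xa = 0$, so they are $G$-equivariant.

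The diagonal action of $G$ on $\calU_i \times_{\P_A} Z$ is free, and it preserves every open subset. Hence the quotient
\[ Q_i = (\calU_i \times_{\P_A} Z)/G \]
is a scheme, the projection to it is a $G$-torsor, and its formation commutes with base change \cite[V, Th\'eor\`eme 4.1]{SGA3}. It is smooth over $A$, as it has a finite flat cover by a smooth $A$-scheme.

\smallskip\noindent{\em Step 4: gluing.}
The isomorphisms $\sigma_{ij} = \theta_{ij} \times \tau(bv_{ij})$ are $G$-equivariant, so they identify $Q_j$ with $Q_i$ over $\{X_iX_j \neq 0\}$. By \eqref{eq:obstruction}, \eqref{eq:cocycles} and the relation $x^n = ab$, we have
\[ \sigma_{ij}\sigma_{jl}\sigma_{il}^{-1} = \big(\mathrm{id} + a\,\rho(b\gamma_{ijl})\big) \times \tau(b\gamma_{ijl}). \]
By Lemma \ref{lem:group} (4), the right side is the diagonal action of a section $g_{ijl}$ of $G$ with $\pr(g_{ijl}) = b\gamma_{ijl}$. It therefore induces the identity on the quotient. Thus the $Q_i$ glue to a smooth $A$-scheme $\calU$.

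\smallskip\noindent{\em Step 5: cutting down.}
On special fibres, $G$ acts trivially on $\calU_i$, and $\sigma_{ij}$ is the identity. So the special fibre of $\calU$ is
\[ U = (Y \times_{\P_k} Z_k)/G_k \ \subset\ \overline{U} = (Y \times_{\P_k} \overline{Z}_k)/G_k. \]
Since $G_k$ has height one, $\overline{U}$ is finite over the Frobenius twist of the projective bundle $Y \times_{\P_k} \overline{Z}_k$, and is homeomorphic to it. Hence $\overline{U}$ is a projective variety, and $\overline{U} - U$ has codimension $d+1$. The fibres of $U \to Y$ are smooth, being free quotients of fibres of $Z$.

Fix a closed point $y_0 \in Y$, and let $Y' \subset \overline{U}$ be the intersection of $\dim(U) - d$ general members of the linear system of Lemma \ref{lem:cut}. Then $Y'$ misses $\overline{U} - U$ for dimension reasons. By Bertini's theorem, $Y'$ is smooth of dimension $d$ and meets the fibre over $y_0$ transversally. This intersection is non-empty by ampleness. So some connected component of $Y'$ is a separable alteration of $Y$. The equations of $Y'$ lift to $\calU$, and by the Jacobian criterion they cut out a smooth $A$-scheme lifting $Y'$. Thus $Y$ satisfies $\calL(A)$.
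\end{proof}

\begin{remark}
The map $Y' \to Y$ is not lifted in this construction, as the action in Step 3 destroys it. Note also that the relations $xa = xb = 0$ are used throughout, because $\pr$ only exists modulo $\pi$. Together with $ab = x^n \neq 0$, they cannot hold in a quotient of a valuation ring. The next section shows that some such restriction is unavoidable.
\end{remark}

\section{A bound over valuation rings}
\label{sec:dvr}

We now turn to Theorem \ref{thm:dvr}. We construct the surface first, then prove a vanishing theorem for truncated lifts, and finally combine the two.

\subsection{The surface}

The construction combines Kodaira's branched covers of products of curves \cite{Kod67} with pullback by Frobenius, in the spirit of Szpiro's examples \cite{Szp79}.

\begin{proposition}
\label{prop:surface}
There is a smooth projective surface $X$ over $\overline{\F}_p$, finite over a product of curves of genus $\geq 2$, such that $\Omega^1_X \simeq L_1 \oplus L_2$ with $L_1$ and $L_2$ ample.
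\end{proposition}
\begin{proof}
Let $C$ be a smooth projective curve of genus $g \geq 2$ over $\overline{\F}_p$ that is defined over $\F_p$, with Frobenius endomorphism $F$. Let $\Delta \subset C \times C$ be the diagonal, and set
\[ \Gamma_1 = (\mathrm{id} \times F)^*\Delta, \qquad \Gamma_2 = (F \times \mathrm{id})^*\Delta, \qquad K_i = \pr_i^*\Omega^1_C. \]
Let $h_i$ be a local equation of $\Gamma_i$ pulled back from one of $\Delta$. Since $dF = 0$, the form $dh_i$ is a generator of the subbundle $K_i \subset \Omega^1_{C \times C}$ near $\Gamma_i$. In particular, the $\Gamma_i$ are smooth and meet transversally.

Fix $m \geq 2$ prime to $p$. Let $C' \to C$ be the \'etale cover obtained by pulling back multiplication by $m$ on the Jacobian. It kills $H^1(C,\Z/m)$ and $H^2(C,\Z/m)$. By the K\"unneth formula and the Kummer sequence, both $\calO(\Gamma_i)$ become $m$-th powers on $C' \times C'$. Let $X$ be a component of the fibre product of the two resulting $m$-fold cyclic covers of $C' \times C'$ branched over the $\Gamma_i$. It is smooth, and $\Gamma_i$ pulls back to $mR_i$ for a smooth divisor $R_i$. \'Etale locally, $R_i$ has an equation $w_i$ with $w_i^m = h_i$, so $dh_i = mw_i^{m-1}dw_i$. It follows that
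\[ \Omega^1_X = L_1 \oplus L_2, \qquad \text{where } L_i = K_i|_X \otimes \calO_X((m-1)R_i). \]

The bundle $L_1^m$ is the pullback of $D = mK_1 + (m-1)\Delta$ along the composite of $X \to C \times C$ with $\mathrm{id} \times F$, which is finite. We have $D \cdot \Delta = 2g-2$ and $D \cdot K_1 = (m-1)(2g-2)$, so $D^2 > 0$. An irreducible curve other than $\Delta$ meets both $K_1$ and $\Delta$ non-negatively, and one of them positively. Thus $D$ is ample by the Nakai--Moishezon criterion. Hence $L_1$ is ample, and so is $L_2$ by symmetry.
\end{proof}

We will also need an asymptotic vanishing statement of a well-known type. We include the argument since $Y$ is not assumed to be projective.

\begin{lemma}
\label{lem:asymptotic}
Let $f:Y \to X$ be a surjection from a smooth proper variety over $k$ to a projective surface. Let $M = f^*L$ with $L$ ample, and let $E$ be a vector bundle on $Y$. Then $H^0(Y,M^{-1}) = 0$, and for all large powers $q$ of $p$ we have
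\[ H^0(Y,E \otimes M^{-q}) = H^1(Y,M^{-q}) = 0. \]
\end{lemma}
\begin{proof}
By Stein factorisation, we may assume that $X$ is normal and $f_*\calO_Y = \calO_X$. The statements on $H^0$ follow, as $f_*E$ is torsion free. For $H^1$, we may assume that $L$ is very ample. Choose $D \in |L|$ containing no associated point of $\R^1f_*\calO_Y$, and set $D' = f^*D$. Then $f_*\calO_{jD'} = \calO_{jD}$, so $H^0(\calO_{jD'}) = k$ for $j \gg 0$ by the lemma of Enriques--Severi--Zariski. For such $j$,
\[ H^1(Y,M^{-j}) = \ker\big(H^1(\calO_Y) \to H^1(\calO_{jD'})\big). \]
These subspaces decrease to a stable value $N$, which is preserved by Frobenius. Frobenius is injective on $N$, since its kernel on $H^1(Y,M^{-j})$ is a subquotient of $H^0(Y,\Omega^1_Y \otimes M^{-pj})$, which vanishes for $j \gg 0$. So if $N \neq 0$, then it contains a non-zero fixed vector. By Artin--Schreier theory, this gives a connected \'etale $\Z/p$-cover $Y' \to Y$ that splits over $D'$. But the preimage of $D$ in $Y'$ is connected, because an ample divisor on the Stein factorisation of $Y' \to X$ is connected. Thus $N = 0$.
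\end{proof}

\subsection{A vanishing theorem for truncated lifts}

\begin{notation}
\label{not:prism}
Let $O$ be the ring of integers of a complete algebraically closed extension of $\mathbf{Q}_p$, with residue field $k$. Choose $t \in O^\flat$ with $t^\sharp = p$, and write $t^a$ for an element of valuation $a \cdot v(t)$, where $a$ is a positive rational number. Set
\[ \Ainf = \W(O^\flat), \qquad \xi = p - [t], \qquad \Lambda_a = O^\flat/t^a, \qquad c = \frac{1}{p-1}. \]
Thus $\Ainf/\xi = O$ and $\Lambda_1 = O/p$, and Frobenius identifies $\Lambda_{a/p}$ with $\Lambda_a$. Note that $(1+c)/p = c$. Fix a rational number $\epsilon > c$, and set $\varpi = (t^\epsilon)^\sharp$. Let $\calY$ be a smooth proper scheme over $O/p\varpi$ with connected special fibre $Y$. For $a \leq 1$, write $Y_a = \calY \otimes \Lambda_a$. All sheaves below live on the topological space of $Y$.
\end{notation}

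Although $\calY$ need not lift to $O$, its prismatic cohomology makes sense over $\Lambda_{p\epsilon}$. The principle that reductions of prismatic cohomology depend only on a truncation of the scheme appears in \cite{HLS24}, and prisms like the one used next appear in \cite{AKN24}.

\begin{construction}
\label{cons:K}
Let $\mathbb{A} = \Ainf\{p[t^\epsilon]/\xi\}^\wedge$ be the derived $(p,\xi)$-completed $\delta$-ring obtained by freely adjoining an element $y$ with $\xi y = p[t^\epsilon]$. As $p\varpi$ is a nonzerodivisor of $O$, the ring $\mathbb{A}$ is discrete and $\xi$-torsion free \cite[Example 7.9]{BS22}. The quotient $\mathbb{A}/\xi$ is an $O/p\varpi$-algebra, so $(\mathbb{A},\xi)$ is a bounded prism. The element $p[t^\epsilon]$ is the Verschiebung of $[t^{p\epsilon}]$, so it vanishes in the $\delta$-ring $\W(\Lambda_{p\epsilon})$. Sending $y$ to $0$ in this ring and projecting to $\Lambda_{p\epsilon}$, we get a map of $\Ainf$-algebras
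\[ \mathbb{A} \to \Lambda_{p\epsilon}. \]

Consider the prismatic site of $\calY \otimes \mathbb{A}/\xi$ over $\mathbb{A}$. Choose a finite affine cover $\{U_i\}$ of $\calY$ and embeddings of the $U_i$ in affine spaces. Taking prismatic envelopes in the free $\delta$-rings on the coordinates gives weakly initial prisms $B_i$ over the $U_i$, as in \cite[\S 4]{BS22}. Let $B^\bullet$ be the \v{C}ech conerve of $\prod_i B_i$. Its terms are products of envelopes of the same kind for the intersections of the $U_i$. Envelopes of relative regular sequences are $(p,\xi)$-completely flat and commute with change of the base prism \cite[Proposition 3.13]{BS22}. Hence, for $0 < a \leq p\epsilon$, we have a simplicial affine scheme
\[ Z_{a,\bullet} = \Spec(B^\bullet \otimes_{\mathbb{A}} \Lambda_a) \]
that is flat over $\Lambda_a$. For $a \leq 1$, it is augmented to $Y_a$. For all $a$, it therefore has a continuous augmentation $\nu$ to $Y$, under which affine opens have affine preimages. Set
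\[ \calK_a = \nu_*\calO_{Z_{a,\bullet}} \qquad \text{and} \qquad \calA_a = \calH^0(\calK_a). \]
Then $\calA_a$ is a sheaf of $\Lambda_a$-algebras, and $\calK_a$ is a complex of $\calA_a$-modules. By flatness, there are exact sequences
\begin{equation}
\label{eq:devissage}
0 \to \calK_{a-b} \xrightarrow{\ t^b\ } \calK_a \to \calK_b \to 0 \qquad (0 < b < a).
\end{equation}
Raising to the $p$-th power defines maps $F:\calK_{a/p} \to \calK_a$.
\end{construction}

\begin{lemma}
\label{lem:local}
The complexes $\calK_a$ have the following properties.
\begin{enumerate}
\item There is a vector bundle $\mathcal{E}$ on $Y_1$ such that $\calA_a = \calO_{Y_a}$ and $\calH^1(\calK_a) = \mathcal{E}|_{Y_a}$ for $a \leq 1$.
\item The cone $\calQ_a$ of $F:\calK_{a/p} \to \calK_a$ has no cohomology in negative degrees, and $t$ kills $\calH^0(\calQ_a)$. In particular, $F:\calA_{a/p} \to \calA_a$ is injective.
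\item For $a > 1$, the image of $\calA_a \to \calA_{a-1}$ lies in $F(\calA_{(a-1)/p})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be an affine open subset of some $U_i$, and lift $\calO_{\calY}(U)$ to a $p$-completely smooth $O$-algebra $R$ of relative dimension $d$. Let $D$ be the prismatic cohomology of $R$ over $\Ainf$, computed by a \v{C}ech--Alexander complex $D^\bullet$. Both $D^\bullet \widehat{\otimes} \mathbb{A}$ and the restriction of $B^\bullet$ to $U$ are \v{C}ech conerves of weakly initial prisms over $U \otimes \mathbb{A}/\xi$. So they are homotopy equivalent as cosimplicial prisms over $U \otimes \mathbb{A}/\xi$. Since $\Lambda_a$ is the quotient of $\Ainf$ by a regular sequence, this gives identifications
\[ \calK_a(U) \simeq D \otimes^{\L}_{\Ainf} \Lambda_a, \]
compatible with change of $a$. Under them, $F$ is the base change of the Frobenius $\varphi^*D \to D$.

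The Hodge--Tate comparison \cite[Theorem 6.3]{BS22} says that $H^i(D/\xi) \simeq \Omega^i_{R/O}$, the isomorphism for $i = 0$ being the structure map. These modules are finite projective over $R$, which proves (1) with $\mathcal{E} = \calH^1(\calK_1)$.

By \cite[Theorem 15.3]{BS22}, the Frobenius $\varphi^*D \to D$ is identified with the natural map $\L\eta_\xi D \to D$. Represent $D$ by a $\xi$-torsion free complex $C$ in degrees $[0,d]$. The cone of Frobenius is then $Q = C/\eta_\xi C$, where
\[ (\eta_\xi C)^i = \{z \in \xi^iC^i \mid dz \in \xi^{i+1}C^{i+1}\}. \]
The images of the $\xi^jC$ form a finite filtration of $Q$ with graded pieces $\tau^{>j}(D/\xi)$ for $0 \leq j < d$. Thus the fibre of $Q \to \tau^{>0}(D/\xi)$ is an iterated extension of complexes $\Omega^i_{R/O}[-i]$ with $i \geq 2$. Now $\Omega^i_{R/O}$ is flat over $O$, and $O \otimes^{\L}_{\Ainf} \Lambda_a$ is the cone of $t$ on $\Lambda_a$. So $\Omega^i_{R/O}[-i] \otimes^{\L}_{\Ainf} \Lambda_a$ lies in degrees $i-1$ and $i$. It follows that $Q \otimes^{\L} \Lambda_a$ lies in degrees $\geq 0$, and that there is an injection
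\[ H^0(Q \otimes^{\L}_{\Ainf} \Lambda_a) \hookrightarrow \Omega^1_{R/O} \otimes_O \Lambda_a[t], \]
compatible with change of $a$, where $\Lambda_a[t]$ denotes the $t$-torsion. This proves (2). For $a > 1$, the module $\Lambda_a[t]$ maps to zero in $\Lambda_{a-1}$. So $\calH^0(\calQ_a) \to \calH^0(\calQ_{a-1})$ is zero, which gives (3).
\end{proof}

By (1), each $\calA_a$ maps to $\calO_Y$. So an invertible $\calA_a$-module $\calM$ has a {\em reduction}, which is a line bundle on $Y$. For $b \leq a$, we abbreviate
\[ H^i_b(\calM^{-1}) = H^i(Y,\calK_b \otimes_{\calA_a} \calM^{-1}). \]
The following vanishing theorem is proved by Raynaud's descending induction on Frobenius powers \cite[\S 2]{DI87}. The constant $c$ arises as it does in the torsion bounds of \cite{LL22}. See \cite{Bha20} for Kodaira vanishing up to finite covers when there is a lift to characteristic $0$.

\begin{proposition}
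\label{prop:vanishing}
Let $f:Y \to X$ be a surjection to a projective surface over $k$, and let $0 < a \leq p\epsilon$. Let $\calM$ be an invertible $\calA_a$-module with reduction $M$. Assume that $M^{p^j}$ is the pullback of an ample line bundle on $X$ for some $j$. Then
\[ H^0_a(\calM^{-1}) = 0 \qquad \text{and} \qquad t^c \cdot H^1_a(\calM^{-1}) = 0. \]
\end{proposition}
\begin{proof}
For $b \leq \min(a,1)$, Lemma \ref{lem:local} (1) gives $H^0_b(\calM^{-1}) = H^0(Y_b,\calM^{-1})$ and an exact sequence
\[ 0 \to H^1(Y_b,\calM^{-1}) \to H^1_b(\calM^{-1}) \to H^0(Y_b,\mathcal{E} \otimes \calM^{-1}). \]
The cohomology of a vector bundle on $Y_b$ is a perfect complex over the local ring $\Lambda_b$. So it vanishes in any degree in which the cohomology of the restriction to $Y$ does. By Lemma \ref{lem:asymptotic} and \eqref{eq:devissage}, we get $H^0_b(\calM^{-1}) = 0$ for all $b \leq a$. For the same reason, if $q$ is a large power of $p$, then $H^1$ vanishes, at every level, for all invertible modules with reduction $M^q$. By descending induction, we may thus assume the proposition for all invertible modules with reduction $M^p$.

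There is nothing to prove if $a \leq c$. Otherwise, set $b = \min(a,\epsilon)$, so that $b > c$. Let $\calM'$ be the base change of $\calM$ along $\calA_a \to \calA_b \xrightarrow{F} \calA_{pb}$; its reduction is $M^p$. We have an exact sequence of $\Lambda_b$-modules
\[ H^0(Y,\calH^0(\calQ_{pb}) \otimes \calM^{-1}) \to H^1_b(\calM^{-1}) \xrightarrow{\ F\ } H^1_{pb}(\calM'^{-1}), \]
in which $\Lambda_b$ acts on the outer terms through the Frobenius $\Lambda_b \simeq \Lambda_{pb}$. For this action, the left term is killed by $t^{1/p}$ by Lemma \ref{lem:local} (2), and the right term is killed by $t^{c/p}$ by induction. Hence $t^{(1+c)/p} = t^c$ kills $H^1_b(\calM^{-1})$.

Finally, \eqref{eq:devissage} and the vanishing of $H^0$ identify $H^1_b(\calM^{-1})$ with the $t^b$-torsion of $H^1_a(\calM^{-1})$. So every element of $H^1_a(\calM^{-1})$ killed by $t^b$ is killed by $t^c$. As $b > c$, and as a power of $t$ kills this module, $t^c$ kills all of it.
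\end{proof}

\subsection{Dividing by Frobenius}

We can now prove the bound.

\begin{proof}[Proof of Theorem \ref{thm:dvr}]
Let $X$ be the surface of Proposition \ref{prop:surface}. A rational map from a smooth variety to a curve of positive genus is a morphism, and $X$ is finite over a product of such curves. So the given rational map is a surjective morphism $Y \to X_k$.

Suppose that $Y$ lifts to $V/\pi^n$ with $n > e(p+1)/(p-1)$. Embed $V$ in the ring of integers $O$ of a completed algebraic closure of its completed fraction field. We are then in the situation of Notation \ref{not:prism}, with
\[ \epsilon = n/e - 1 > 2c. \]
Descend $X$, with the decomposition of $\Omega^1_X$, to a surface $X_0$ over a finite field. We regard $X_0$ as a smooth $\F_p$-scheme, and write $f:Y \to X_0$ for the induced map.

By a {\em map of level $a$} we mean a homomorphism of sheaves of rings $g:f^{-1}\calO_{X_0} \to \calA_a$ whose reduction $\overline{g}:f^{-1}\calO_{X_0} \to \calO_Y$ satisfies $F^i \circ \overline{g} = F^j \circ f^*$ for some $i,j \geq 0$. Such a $g$ amounts to a morphism from the simplicial scheme $Z_{a,\bullet}$ to $X_0$ with reduction of this form. The invertible $\calA_a$-modules $g^*L_1$ and $g^*L_2$ satisfy the hypothesis of Proposition \ref{prop:vanishing}. Set $a_0 = p\epsilon - c$. We claim:
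\begin{enumerate}
\item There is a map of level $a_0$.
\item If $c < b < a_0$, then every map of level $b$ lifts to a map of level $a_0$.
\item For every map $g$ of level $a_0$, there is a map $g'$ of level $a_0$ with $F \circ \overline{g}' = \overline{g}$.
\end{enumerate}

For (1), note that $k$ is the colimit of the $\Lambda_b$ as $b \to 0$, and that $X_0$ is finitely presented over $\F_p$. So $f$ extends to $Y_b$ for $b = a_0/p^j$ with $j \gg 0$. Now compose with $F^j:\calA_b \to \calA_{a_0}$.

For (2), let $g$ have level $b$, and set $s = \min(b,p\epsilon - b)$, so that $s > c$. Then $Z_{b+s,\bullet}$ is a square-zero thickening of $Z_{b,\bullet}$ with ideal $\calO_{Z_{s,\bullet}}$. As $X_0$ is smooth, $g$ extends to the affine scheme $Z_{b+s,0}$. The two pullbacks of this extension to $Z_{b+s,1}$ differ by a $1$-cocycle. Its class
\[ o \in H^1_s(g^*L_1^{-1}) \oplus H^1_s(g^*L_2^{-1}) \]
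is the obstruction to lifting $g$ to level $b+s$, and its image in $H^1_{s-c}$ is the obstruction to lifting $g$ to level $b+s-c$. On each summand, the composite
\[ H^1_s \to H^1_{s-c} \xrightarrow{\ t^c\ } H^1_s \]
is multiplication by $t^c$, which vanishes by Proposition \ref{prop:vanishing}. The second map is injective, as $H^0_c = 0$. So the first map is zero, and $g$ lifts to level $b+s-c = \min(2b-c,a_0)$. Each such step either reaches $a_0$ or doubles $b-c$, which proves (2).

For (3), observe that $(a_0-1)/p = \epsilon - c > c$; in particular, $a_0 > 1$. By Lemma \ref{lem:local} (2) and (3), the image of $g$ in level $a_0-1$ is $F \circ g'$ for a unique map $g'$ of level $\epsilon - c$. By (2), $g'$ lifts to level $a_0$.

By (1) and repeated use of (3), every function in the image of $f^*$ is a $p^j$-th power in $k(Y)$ for all $j$. As $\bigcap_j k(Y)^{p^j} = k$, this contradicts the surjectivity of $Y \to X_k$.
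\end{proof}

\begin{remark}
Theorem \ref{thm:dvr} explains why the rings in \S \ref{sec:main} need many variables. Let $Y$ be a smooth proper variety dominating $X_k$, and present its versal deformation ring as $\W(k)[[t_1,\dots,t_h]]/J$ with $h = \dim H^1(Y,\Theta_Y)$. Since $(p+1)/(p-1) \leq 3$, Theorem \ref{thm:dvr} and the valuative criterion for integral dependence show that $p^3$ is integral over $J$. In a regular local ring of dimension $h+1$, the integral closure of $J^{h+1}$ lies in $J$ \cite{LS81}. Hence $p^{3(h+1)} \in J$. Thus, as $Y$ varies, the least power of $p$ lying in $J$ is unbounded by Theorem \ref{thm:main}, but it can grow only if $h$ does.
\end{remark}

\begin{remark}
We do not know whether the constant $(p+1)/(p-1)$ is optimal. In particular, we do not know whether every proper variety has a smooth alteration that lifts to $V/\pi^{e+1}$ for some $V$.
\end{remark}

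\end{document}
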